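\documentclass[11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{mathtools,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bC}{\mathbf C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Logarithmic special Lagrangian singularities]{Obstructed Legendrian curves and logarithmic special Lagrangian singularities in all dimensions above two}
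\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every \(m\geq4\) and every rational \(q\in(0,1/4]\cup\{1/2\}\), we
construct an exact embedded special Lagrangian germ in \(\C^m\) that
converges to a regular multiplicity-one tangent cone at the sharp rate
\(|\log r|^{-q}\). Any finite set of these exponents occurs at a single
cone. The cones come from obstructed Legendrian curves in \(\PP^3\). In
\(\C^3\), the lowest possible dimension, we construct an embedded germ
with rate \(|\log r|^{-1}\) whose tangent cone is the Harvey--Lawson cone
with multiplicity seven. We also show that \(\C^m\) contains a Jacobi
nonintegrable regular cone for every \(m\geq3\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(\bC\subset\C^m\) be a special Lagrangian cone \cite{HarveyLawson},
with the holomorphic volume form \(\Omega\) normalized so that \(\bC\)
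has phase zero. We call \(\bC\) \emph{regular} if its link \(\Sigma\) is
a closed connected embedded submanifold of the unit sphere. Nearby
Legendrian links are described by functions on \(\Sigma\), and the
special Legendrian equation linearizes to \(\cJ f=0\), where
\[
 \cJ:=\Delta_\Sigma-2m,\qquad \Delta_\Sigma\geq0 .
\]
The cone is \emph{Jacobi integrable} if each element of \(\ker\cJ\) is
tangent to a smooth curve of special Legendrian links
\cite[Definition~6.7]{JoyceI}. A special Lagrangian with such a tangent
cone, of multiplicity one, converges to it at a power rate
\cite[Section~6.3]{JoyceI}.

Chen and Lien \cite{ChenLien} recently proved that the Harvey--Lawson
cones \(C_{HL}^8\) and \(C_{HL}^9\) are not integrable. They constructed
germs converging at the rate \(|\log r|^{-1/2}\) to each of these cones,
and at the rate \(|\log r|^{-1}\) to \(C_{HL}^9\). The Jacobi fields they
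use exist on Harvey--Lawson cones only in these two dimensions. We show
that both phenomena begin in dimension three, and that from dimension
four onward the convergence can be arbitrarily slow.

\subsection{Non-integrable cones}

\begin{theorem}\label{thm:nonint}
For every \(m\geq3\) there is a Jacobi nonintegrable regular special
Lagrangian cone in \(\C^m\). For \(m=3\), the cone over the torus
\begin{equation}\label{eq:torus}
 \bigl\{(x_1e^{3is},x_2e^{5is},x_3e^{-8is}):\ s\in\R,\ x\in S^2,\
 3x_1^2+5x_2^2=8x_3^2,\ x_3>0\bigr\}
\end{equation}
is an example.
\end{theorem}

The torus \eqref{eq:torus} belongs to the \(U(1)\)-invariant family of
\cite{CastroUrbano,Haskins,JoyceSym}. Its obstructed Jacobi field comes
from the identity \(3^2+3\cdot5+5^2=7^2\). Thus the integrability
hypotheses in the uniqueness theorems of \cite{CollinsLi,YangLi} can fail
for an embedded torus in \(S^5\).

\subsection{Logarithmic singularities}

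We say that a germ \(L\) \emph{converges to \(\bC\) with exponent \(q\)}
if, for all small \(r\), the rescaling \(r^{-1}L\) is the graph of a
normal field \(\nu_r\) over \(\bC\cap\{1/2<|z|<2\}\) and
\begin{equation}\label{eq:rate}
 c|\log r|^{-q}\leq\|\nu_r\|_{C^1}\leq C|\log r|^{-q}
\end{equation}
for some \(c,C>0\). The exponent is unchanged by unitary maps and
dilations.

\begin{theorem}\label{thm:slow}
Let \(m\geq4\), and let \(\mathcal Q\) be a finite subset of
\(\{\frac12\}\cup\bigl(\Q\cap(0,\frac14]\bigr)\). There is a regular
special Lagrangian cone \(\bC\subset\C^m\) such that, for each
\(q\in\mathcal Q\), some exact embedded special Lagrangian germ \(L_q\)
converges to \(\bC\) with exponent \(q\). Each \(L_q\) has an isolated
singularity at the origin, where its unique tangent cone is \(\bC\) with
multiplicity one.
\end{theorem}

\begin{theorem}\label{thm:three}
There is an exact embedded special Lagrangian germ \(L\subset\C^3\) with
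an isolated singularity at the origin whose unique tangent cone is
\(C_{HL}^3\) with multiplicity seven. Its rescalings are normal graphs
over a connected sevenfold cover of \(C_{HL}^3\cap\{1/2<|z|<2\}\) and
satisfy \eqref{eq:rate} with \(q=1\).
\end{theorem}

Special Lagrangian surfaces in \(\C^2\) are holomorphic curves for
another complex structure, so they converge to their tangent cones at a
power rate. Logarithmic singularities therefore exist in \(\C^m\) exactly
when \(m\geq3\). Choi and Hung \cite[Theorem~2.6]{ChoiHung} proved that
convergence to a regular multiplicity-one cone is either at a power rate
or has a rational exponent \(q\leq1\), taken from a finite set determined
by the cone. Hence Theorem~\ref{thm:slow} gives all possible exponents in
\((0,1/4]\), and \(\mathcal Q\) cannot be infinite.

We do not decide whether a regular multiplicity-one example exists in
\(\C^3\), or whether any exponent in \((1/4,1)\) other than \(1/2\)
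occurs. Nor do we obtain the exponent \(1\) with multiplicity one, which
\cite{ChenLien} gives in \(\C^9\).

For Theorem~\ref{thm:slow} we start from the cone over a holomorphic
Legendrian curve \(Y\subset\PP^3\), which is special Lagrangian in
\(\C^4\). Suppose that the deformation space of \(Y\) is cut out by
equations \(g(u)=0\). The main step, Proposition~\ref{prop:volume}, shows
that the reduced volume of the link satisfies
\[
 W(u)\asymp|g(u)|^2
\]
in a suitable symmetry class. The positive sign is the one that produces
slow convergence at the vertex. Vakil's universality theorem \cite{Vakil}
allows us to prescribe \(g\). If \(g\) vanishes to order \(\rho\) along a
suitable arc, the gradient flow of \(W\) has a trajectory of size
\(\tau^{-1/(2\rho-2)}\), where \(\tau=-\log r\).

Simon \cite{Simon} proved uniqueness of regular multiplicity-one tangent
cones. Adams and Simon \cite{AdamsSimon} constructed slowly converging
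minimal submanifolds from the leading term of the reduced volume, and
Lemma~\ref{lem:leading} is a version of their result. Our exponents
\(q\leq1/4\) arise in directions where that term vanishes. They show that
the exponent in the logarithmic estimates of \cite{ESV,Simon} cannot
depend on the dimension alone.

Legendrian curves in \(\PP^3\) were studied by Bryant \cite{Bryant}, and
their deformation theory by Merkulov \cite{Merkulov}. We use Loo's
description of them by pairs of maps to \(\PP^1\) \cite{Loo}. Ohnita
\cite{Ohnita} used the complex symplectic group to deform a homogeneous
special Legendrian in \(S^7\). Our reduction to a flow is a form of the
center manifold method \cite{Mielke}. The Jacobi field in
Theorem~\ref{thm:three} adapts the triadic configuration of
\cite{ChenLien} to a covering torus.

\section*{AI Usage Statement}
This manuscript was prepared by an AI model. None of the proofs relies on
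machine computation.

\section{The Phase Equation and the Reduced Volume}\label{sec:phase}

\subsection{Lagrangian graphs over a cone}

Let \(\bC\) be regular. Write \(J\) for the complex structure, \(R\) for
the radial vector field, \(r=|z|\) and \(\tau=-\log r\). The affine normal
spaces of \(\bC\) are Lagrangian. By Weinstein's theorem
\cite[Section~4]{JoyceI}, there is a unique symplectic identification of
a neighborhood of the zero section of \(T^*(\bC\setminus\{0\})\) with a
neighborhood of \(\bC\setminus\{0\}\) that fixes the cone and takes
fibers into normal spaces. By uniqueness, it is compatible with dilations
and with the symmetries of \(\bC\).

For a small \emph{potential} \(f(\tau,y)\), \(y\in\Sigma\), the graph of
\(d(r^2f)\) is thus a Lagrangian normal graph. We choose signs so that its
normal field is \(-J\nabla(r^2f)\) up to quadratic terms. Its phase
\(\cE(f)\) is a smooth function of \(y\) and the second jet of \(f\). The
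linearization is the Laplacian of the cone applied to \(r^2f\), namely
\[
 \cL f=-f_{\tau\tau}+(m+2)f_\tau+\cJ f .
\]
If \(f\) is independent of \(\tau\), the graph is a cone. We denote its
Legendrian link by \(\Sigma_f\) and its phase by \(F(f)\). Every
Legendrian close to \(\Sigma\) has this form, because a closed one-form
that is homogeneous of degree two is exact.

A \emph{symmetry class} is given by a compact group \(\Gamma\) of unitary
and antiunitary maps preserving \(\bC\). It acts on potentials and phases
by \(f\mapsto\pm f\circ\gamma^{-1}\), with the minus sign for antiunitary
\(\gamma\). Let \(E\) be the invariant part of \(\ker\cJ\), let \(P\) be
the \(L^2\) projection onto \(E\), and let \(Q=1-P\) on invariant
functions. This section and Section~\ref{sec:flow} also apply to a finite
cover of \(\Sigma\) on which \(\Gamma\) acts.

\subsection{Reducing families}

Put \(\cW(f)=\int_{\Sigma_f}\iota_R\re\Omega\). Since
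\(d\iota_R\Omega=m\Omega\), a variation of \(\Sigma_f\) with normal
velocity \(-J\nabla(r^2h)=-2hJR-J\nabla h\) changes \(\cW\) at the rate
\(2m\int h\sin F(f)\). Therefore
\begin{equation}\label{eq:first-variation}
 D\cW(f)[h]=2m\langle F(f),h\rangle_{L^2}
 +O\bigl(\|f\|_{C^2}\|F(f)\|_{C^0}\|h\|_{C^2}\bigr).
\end{equation}

Fix \(\alpha\in(0,1)\). A \emph{reducing family} is a smooth map \(\Phi\)
from a neighborhood of \(0\in E\) to the smooth invariant potentials on
\(\Sigma\) such that
\begin{equation}\label{eq:reducing}
 \Phi(v)=v+O(|v|^2),\qquad
 \|QF(\Phi(v))\|_{C^{0,\alpha}}\leq C|v|\,|PF(\Phi(v))| .
\end{equation}
The implicit function theorem always provides one with \(QF(\Phi(v))=0\).
The \emph{reduced volume} is \(W(v)=\cW(\Phi(v))-\cW(0)\). By
\eqref{eq:first-variation},
\begin{equation}\label{eq:gradient}
 \nabla W=2m\,PF(\Phi(v))+O(|v||\nabla W|),\qquad
 \|F(\Phi(v))\|_{C^{0,\alpha}}\leq C|\nabla W|\leq C'|v|^2 .
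\end{equation}

\begin{lemma}\label{lem:quartic}
Let \(f_\xi\) be a smooth curve of potentials on \(\Sigma\) with \(f_0=0\)
and \(F(f_\xi)=O(\xi^3)\). If \(\cW(f_\xi)-\cW(0)=c\xi^4+O(\xi^5)\) with
\(c\neq0\), then \(\bC\) is Jacobi nonintegrable.
\end{lemma}

\begin{proof}
The initial velocity of \(f_\xi\) lies in \(\ker\cJ\). Suppose that a
curve \(f^*_\xi\) of solutions of \(F=0\) has the same velocity. Then
\(f_\xi-f^*_\xi=\xi^2h+O(\xi^3)\), and comparing phases gives
\(\cJ h=0\). Each \(f^*_\xi\) is critical for \(\cW\), so
\(\cW(f^*_\xi)=\cW(0)\). Expanding \(\cW\) at \(f^*_\xi\) gives
\(\cW(f_\xi)-\cW(0)=m\xi^4\langle h,\cJ h\rangle+O(\xi^5)=O(\xi^5)\), a
contradiction.
\end{proof}

\section{Obstructed Legendrian Curves}\label{sec:curves}

\subsection{Complex Lagrangian cones}

Give \(\R^8\) its flat hyperk\"ahler structure \(I,J,K\), with forms
\(\omega_A=\langle A\,\cdot,\cdot\rangle\) and \(\eta_A=\iota_R\omega_A\),
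so that \(d\eta_A=2\omega_A\). In \(I\)-holomorphic coordinates
\((a,b)\in\C^2\oplus\C^2\), write
\[
 \varpi=\omega_J+i\omega_K=da_0\wedge da_1+db_0\wedge db_1,
 \qquad \vartheta=\iota_R\varpi .
\]
The form \(\vartheta\) is a contact form on the projective space \(\PP^3\)
of \(I\), with values in \(\cO(2)\). Special Lagrangians will be taken with
respect to \(J\) and \(\Omega=-\frac12(\omega_K+i\omega_I)^2\). Thus
\begin{equation}\label{eq:split}
 \iota_R\re\Omega=\eta_I\wedge\omega_I-\eta_K\wedge\omega_K .
\end{equation}
A \emph{Legendrian curve} is a smooth connected compact complex curve
\(Y\subset\PP^3\) with \(\vartheta|_Y=0\). On its cone we have
\(\varpi=0\) and \(\Omega=\frac12\omega_I^2\), so the cone is regular and
special Lagrangian.

Let \(G\) be the group of order eight generated by \((a,b)\mapsto(a,-b)\)
and \((a,b)\mapsto(b,a)\). It preserves \(I\), \(J\) and \(K\). For a
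\(G\)-invariant Legendrian curve \(Y\), let \(\cM(Y)\) be the analytic
germ at \(Y\) of the closed subscheme of the Hilbert scheme that
parametrizes \(G\)-invariant Legendrian curves.

Locally \(Y=\{p=z=0\}\) in holomorphic coordinates \((x,p,z)\) with
contact form \(dz-p\,dx\). A Legendrian deformation over any base is then
given by \(z=h\), \(p=\partial_xh\) for a single function \(h\). It
follows that \(V\mapsto-\frac12\vartheta(V)\) identifies the infinitesimal
Legendrian deformations with the sections of \(\cO_Y(2)\). In particular,
\(\cM(Y)\) has tangent space \(H^0(Y,\cO(2))^G\).

\subsection{Curves with prescribed obstructions}

We write \(\fm\) for the maximal ideal of a local ring.

\begin{proposition}\label{prop:curves}
Let \(Z\subset\C^n\) be a scheme supported at the origin and defined by
integer polynomials in \(\fm^2\). Suppose that some coordinate function is
annihilated by \(\fm\) in \(\cO_Z\). Then there is a \(G\)-invariant
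Legendrian curve \(Y\) with \(Y\cap JY=\emptyset\) and
\(\cM(Y)\cong Z\times\C^k\) for some \(k\).
\end{proposition}

\begin{proof}
\emph{A plane curve.} Vakil \cite[Theorem~1.1, M5b]{Vakil} proved that
every singularity of finite type over \(\Z\), in characteristic other than
\(2\) and \(3\), appears up to smooth factors on the scheme of plane curves
with fixed numbers of nodes and cusps. This scheme represents the locally
trivial deformations of the curve in the plane \cite{Wahl}. So there is a
reduced curve \(B\subset\PP^2\) with only nodes and cusps whose germ
\(S(B)\) of locally trivial deformations satisfies
\(S(B)\times\C^i\cong Z\times\C^j\).

If \(i\) functions on \(Z\times\C^j\) restrict to a submersion on \(\C^j\),
they can replace \(i\) of the coordinates of \(\C^j\). Hence
\(S(B)\cong Z\times\C^{j-i}\), and every slice of \(S(B)\) transverse to
its reduced subspace is isomorphic to \(Z\).

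We may take \(B\) irreducible. Indeed, a locally trivial deformation of a
node is a pair of deformations of its branches, so \(S(B)\) is the product
of the germs of the components of \(B\). Slicing each factor writes
\(\cO_Z\) as a tensor product of local Artin algebras. If two of them were
different from \(\C\), the annihilator of \(\fm\) would lie in \(\fm^2\),
contrary to hypothesis. So all factors but one are smooth, and we keep the
remaining component. It is not a line, because its germ is singular.

\emph{The Legendrian lift.} The double cover
\(\PP^1\times\PP^1\to\operatorname{Sym}^2\PP^1=\PP^2\) is branched along a
conic, and maps the rulings to the tangent lines of that conic. Apply a
general projective transformation to \(B\). Then \(B\) meets the conic
transversally at smooth points. Moreover, each common tangent line of the
two curves touches \(B\) at only one point, which is smooth and is not a
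flex. The preimage \(\widetilde B\) of \(B\) is therefore irreducible with
only nodes and cusps. Its tangencies with the rulings are simple, occur at
smooth points, and lie on distinct lines.

With \(x=a_1/a_0\), \(y=b_1/b_0\) and \(\lambda=b_0/a_0\), we have
\(\vartheta=a_0^2(dx+\lambda^2dy)\). Thus the complement of the lines
\(\{a=0\}\) and \(\{b=0\}\) in \(\PP^3\) is an unramified contact double
cover of the space of contact elements of \(\PP^1\times\PP^1\) that are not
tangent to a ruling. The deck transformation is \((a,b)\mapsto(a,-b)\).
Since \(\widetilde B\) has only nodes and cusps, its tangent lines form a
smooth embedded curve of contact elements. Let \(Y\) be the closure of the
preimage of this curve.

Near a tangency with a line \(x=\mathrm{const}\), parametrize
\(\widetilde B\) by \(\mu=-dx/dy\). Then \(Y\) is locally
\begin{equation}\label{eq:branch}
 \lambda\longmapsto[1:x(\lambda^2):\lambda:\lambda y(\lambda^2)],
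 \qquad x'(\mu)=-\mu y'(\mu),\quad y'(0)\neq0 .
\end{equation}
This branch is smooth, and different tangencies give different points of
\(\{b=0\}\). The other ruling is treated in the same way. So \(Y\) is a
smooth embedded \(G\)-invariant curve. Common tangents exist because \(B\)
is not a line, so the double cover is branched and \(Y\) is connected.

\emph{Deformations.} Each step is reversible over a local Artin base. Near
the conic, the double cover has the form \((s,t)\mapsto(s,t^2)\). The
deformations \(s=\psi(t^2)\) of \(\widetilde B\) are exactly its symmetric
deformations, and they correspond to the deformations of \(B\). So the
locally trivial deformations of \(B\) are the same as the symmetric locally
trivial deformations of \(\widetilde B\).

These in turn are the same as the symmetric Legendrian deformations of the
curve of tangent lines. This is clear at smooth points and nodes. At a
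cusp, choose coordinates \((x,y)\) in which the tangent line is \(y=0\),
and let \(p\) be the slope. On the lifted curve, \(p\) is a local parameter
and \(x\) has a nondegenerate critical point. In a Legendrian deformation we
can therefore choose a parameter \(t\) with \(x=x_0+t^2\). The equation
\(dy=2pt\,dt\) gives \(y=A_0(t^2)+t^3A_1(t^2)\) with \(A_1\) a unit. The
image \((y-A_0)^2=A_1^2(x-x_0)^3\) is a trivial deformation of the cusp.
Conversely, a trivial deformation is induced by a local automorphism of the
plane over the base, and this acts on contact elements.

Finally, a Legendrian deformation of \eqref{eq:branch} is a graph over
\(\lambda\). It is invariant under \((a,b)\mapsto(a,-b)\) exactly when it
again has the form \eqref{eq:branch}, so it corresponds to a deformation of
the smooth branch of \(\widetilde B\). Hence \(\cM(Y)\) and \(S(B)\) are
formally isomorphic. They are analytically isomorphic by Artin
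approximation \cite{Artin}.

\emph{Disjointness.} The map \(J\) induces an antiholomorphic involution
\(\sigma\) of \(\PP^2\) that preserves the conic, and \(JY\) is the curve
constructed from \(\sigma B\). The curves constructed from \(B_1\) and
\(B_2\) are disjoint if \(B_1\) and \(B_2\) have no common contact element,
no common point on the conic, and no common tangent line that touches the
conic. The contact elements of \(\PP^2\) form a homogeneous threefold. So
these conditions hold for \((\gamma_1B,\gamma_2\sigma B)\) when
\((\gamma_1,\gamma_2)\) lies in a dense Zariski open subset of
\(PGL_3(\C)^2\). The pairs \((\gamma,\sigma\gamma\sigma)\) are the points of
a real form of this group, so they are Zariski dense. A general position of
\(B\) therefore also gives \(Y\cap JY=\emptyset\).
\end{proof}

\subsection{The reduced volume of a complex Lagrangian cone}

The map \(I\) is antiunitary for \(J\) and preserves the cone over \(Y\).
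We use the symmetry class generated by \(G\) and \(I\).

\begin{proposition}\label{prop:volume}
Let \(Y\) be a \(G\)-invariant Legendrian curve. Suppose that
\(\cM(Y)\subset(\C^N,0)\) is defined by \(g=(g_1,\dots,g_l)\) with
\(g_i\in\fm^2\). Then there are a real-linear identification \(E=\C^N\) and
a reducing family with \(QF(\Phi(u))=0\) such that
\begin{equation}\label{eq:volume}
 W(u)=\sH_u\bigl(g(u),g(u)\bigr),
\end{equation}
where \(\sH_u\) is a smooth family of positive definite real symmetric
bilinear forms on \(\C^l\).
\end{proposition}

\begin{proof}
We may assume that the \(g_i\) generate the ideal \(\cI\) of \(\cM(Y)\)
minimally. Indeed, for other generators \(g'\), write \(g=Ag'\) and
\(g'=A'g\). Then \(\sH_u(A\,\cdot,A\,\cdot)+|(1-A'A)\,\cdot|^2\) is positive
definite and takes the value \(W\) on \(g'\).

\emph{The kernel.} Regard a smooth section of \(\cO_Y(k)\) as a function on
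the punctured cone with \(\phi(\lambda z)=\lambda^k\phi(z)\) for
\(\lambda\in\C^*\). The cone is K\"ahler for \(I\), so its Laplacian is
\(2\bar\partial^*\bar\partial\). This gives
\begin{equation}\label{eq:bochner}
 \langle(\Delta_\Sigma-k(k+2))\phi,\phi\rangle=2\|\bar\partial\phi\|^2
\end{equation}
in \(L^2(\Sigma)\). An invariant potential is odd under \(I\), so its
weights along the Hopf circles are congruent to \(2\) modulo \(4\). By
\eqref{eq:bochner}, only the weights \(\pm2\) contribute to \(\ker\cJ\), and
\(E=\re H^0(Y,\cO(2))^G\).

Let \(\phi\) be a smooth local section of \(\cO_Y(2)\), and put
\(\beta=\bar\partial\phi\) and \(V=-J\nabla\re\phi\). On the cone,
\(\iota_V\varpi\) is the \((1,0)\)-form with real part \(d\re\phi\). Since
\(\beta\) vanishes on \(R\) and \(IR\),
\begin{equation}\label{eq:V}
 \iota_V\varpi=\partial\phi+\bar\beta,\qquad \vartheta(V)=-2\phi .
\end{equation}
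So the infinitesimal Legendrian deformation given by a holomorphic section
\(\phi\) has potential \(\re\phi\). This identifies \(E\) with the tangent
space \(\C^N\) of \(\cM(Y)\).

\emph{The obstruction classes.} Cover \(Y\) by finitely many discs \(U_j\)
lying in charts \((x,p,z)\) as above. We allow the discs to shrink slightly.
Over \(U_j\), the universal curve is given by a function \(h_j(x,u)\) with
\(u\in\cM(Y)\). Extend \(h_j\) holomorphically to all small \(u\in\C^N\).
This gives Legendrian discs \(Y_{j,u}\). By adding translates, we arrange
that \(G\) permutes these families.

On an overlap, the discs agree modulo \(\cI\). So in the chart \(j\), the
disc \(Y_{k,u}\) is given by \(h_j+\sum_ig_i(u)m^i_{jk}(x,u)\) with
\(m^i_{jk}\) holomorphic. The \(g_i\) form a basis of \(\cI/\fm\cI\), so the
functions \(m^i_{jk}(\cdot,0)\) define \v Cech cocycles \(c^i\) with values
in \(\cO_Y(2)\). Put \(c(\epsilon)=\sum_i\epsilon_ic^i\) for
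\(\epsilon\in\C^l\).

We claim that \(c(\epsilon)\) is not a coboundary if \(\epsilon\neq0\).
Suppose that it is. Write \(\cO\) for the local ring of \(\C^N\), and let
\(\cI'\subsetneq\cI\) be the kernel of the functional
\(\cI\to\cI/\fm\cI\to\C\) with \(g_i\mapsto\epsilon_i\). After correcting
the \(h_j\), the discs glue to a Legendrian family over \(\cO/\cI'\) that
extends the universal one. Such extensions form an affine space over
\(H^0(Y,\cO(2))\), so one of them is fixed by the finite group \(G\). Its
classifying map \(\cO/\cI\to\cO/\cI'\) is a right inverse of the
projection. It is onto, because it is an isomorphism on \(\fm/\fm^2\). Hence
\(\cI'=\cI\), a contradiction.

\emph{The reducing family.} Say that a smooth family \(A(u)\) of functions
or sections is \emph{divisible}, with \emph{leading part} \(A_0\), if
\(A(u)=A_u(g(u))\) for a smooth family \(A_u\) of real-linear maps on
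\(\C^l\). Local representations of this kind can be patched by a partition
of unity. By Taylor's formula, a smooth map takes two families with
divisible difference to two families with divisible difference, and acts on
the leading part by its derivative.

Let \(f_{j,u}\) be the potential of the cone over \(Y_{j,u}\). It is odd
under \(I\) and satisfies \(F(f_{j,u})=0\). The difference
\(f_{k,u}-f_{j,u}\) is divisible with leading part \(\re c_{jk}(\epsilon)\).
Choose a partition of unity \(\chi_j\) on \(Y\) that is permuted by \(G\).
Then \(f_u=\sum_j\chi_jf_{j,u}\) is invariant and equals \(u+O(|u|^2)\). The
difference \(f_u-f_{j,u}\) is divisible with leading part
\(\re\sum_k\chi_kc_{jk}(\epsilon)\). Consequently \(F(f_u)\) is divisible,
and its leading part has weights \(\pm2\). After averaging, we may assume
that its representation takes invariant values.

Solve \(QF(f_u+w_u)=0\) with \(Pw_u=0\) by the implicit function theorem,
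and set \(\Phi(u)=f_u+w_u\). Then
\[
 w_u=-\Bigl(Q\int_0^1DF(f_u+sw_u)\,ds\Bigr)^{-1}QF(f_u).
\]
So \(w_u\) is divisible, and its leading part has weights \(\pm2\). It
follows that \(\Phi(u)-f_{j,u}\) is divisible with leading part
\(\re\phi_j(\epsilon)\), where the \(\phi_j(\epsilon)\) are smooth sections
of \(\cO_Y(2)\) over \(U_j\) with \(\phi_j-\phi_k=c_{jk}\). The form
\(\beta(\epsilon)=\bar\partial\phi_j(\epsilon)\) is globally defined. By the
claim, it is nonzero when \(\epsilon\neq0\). We now compute the two terms of
\eqref{eq:split} on \(\Sigma_{\Phi(u)}\).

\emph{The \(K\)-term.} The form \(\eta_K\) vanishes on the cone over
\(Y_{j,u}\), so its restriction to \(\Sigma_{\Phi(u)}\) is divisible. By
\eqref{eq:V}, the leading part is
\[
 2\iota_V\omega_K+d(\eta_K(V))
 =2\im(d\phi_j-2\beta)-2\,d\im\phi_j=-4\im\beta .
\]
The Lie derivative of \(\beta\) along the Hopf field \(IR\) is \(2i\beta\),
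and \(\beta\) has type \((0,1)\). Therefore
\[
 \im\beta\wedge d\im\beta=2\eta_I\wedge\re\beta\wedge\im\beta
 =-2|\im\beta|^2\,\mathrm{vol}_\Sigma .
\]
So \(-\int\eta_K\wedge\omega_K=-\frac12\int\eta_K\wedge d\eta_K\) is a
quadratic form in \(g(u)\) with smooth coefficients. At \(u=0\), this form
is \(16\|\im\beta(\epsilon)\|^2\).

\emph{The \(I\)-term.} Consider \(\cW_I=\int\eta_I\wedge\omega_I\) on all
three-manifolds in \(S^7\) near \(\Sigma\). Its first variation along \(V\)
is \(2\int\iota_V\omega_I^2\). On the sphere, \(IR\) lies in the kernel of
\(\omega_I\), so every union of Hopf circles is critical. To find the second
variation at \(\Sigma\), let \(V\) be normal and let \(\dot V\) be its Lie
derivative along \(IR\). On \(\exp(sV)\), the image of \(IR\) differs from
the Hopf field by \(s\dot V+O(s^2)\). Stokes' theorem then gives
\begin{equation}\label{eq:hessian}
 \cW_I(\exp(sV))-\cW_I(\Sigma)=2\int_{[0,s]\times\Sigma}\omega_I^2
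 =2s^2\int_\Sigma\omega_I(V,\dot V)+O(s^3).
\end{equation}

The link over \(Y_{j,u}\) is the exponential graph of a Hopf-invariant
normal field. Patching these fields with the \(\chi_j\) gives a
Hopf-invariant field \(N_u\). Its graph is critical for \(\cW_I\) for every
\(u\), so \(\cW_I\) is constant along this family. The link
\(\Sigma_{\Phi(u)}\) is the graph of \(N_u\) plus a divisible field. Locally,
the leading part of that field is \(-J\nabla\re\phi_j\) plus a
Hopf-invariant field.

Under the Hopf action, \(\varpi\) and \(\partial\phi_j\) have weight \(2\),
and \(\bar\beta\) has weight \(-2\). By \eqref{eq:V}, the leading part is
therefore \(V'+V''\), where
\[
 \dot V'=0,\qquad \iota_{V''}\varpi=\bar\beta,\qquad
 \dot V''=-4IV'',\qquad |V''|=|\im\beta| .
\]
The cross term \(\omega_I(V',\dot V'')\) integrates to zero over each Hopf
circle. Expand \(\cW_I\) at the critical graph of \(N_u\). By Taylor's
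formula, \(\cW_I(\Sigma_{\Phi(u)})-\cW_I(\Sigma)\) is a quadratic form in
\(g(u)\) with smooth coefficients. By \eqref{eq:hessian}, this form is
\(-8\|\im\beta(\epsilon)\|^2\) at \(u=0\).

Adding the two terms gives \eqref{eq:volume} with
\(\sH_0(\epsilon,\epsilon)=8\|\im\beta(\epsilon)\|^2\), which is positive
definite.
\end{proof}

\subsection{Higher dimensions}

We pass to \(m>4\) by a Legendrian product, as in \cite{CastroLiUrbano}.

\begin{proposition}\label{prop:product}
In the setting of Proposition~\ref{prop:volume}, suppose that
\(Y\cap JY=\emptyset\). Then for every \(m\geq4\) there are a regular cone
in \(\C^m\), a symmetry class with \(E=\C^N\), and a reducing family whose
reduced volume has the form \eqref{eq:volume}.
\end{proposition}

\begin{proof}
Let \(m>4\), and let \(T\) be the connected torus of angles
\((\theta_0,\dots,\theta_{m-4})\) with \(4\theta_0+\sum_{j\geq1}\theta_j=0\)
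modulo \(2\pi\). For a Legendrian \(\Sigma'=-\Sigma'\) close to \(\Sigma\),
put
\[
 \widehat\Sigma'=\bigl\{m^{-1/2}(2e^{J\theta_0}z,e^{i\theta_1},\dots,
 e^{i\theta_{m-4}}):\ z\in\Sigma',\ \theta\in T\bigr\}\subset S^{2m-1}.
\]
Two parameters have the same image only if their values of \(\theta_0\)
differ by a multiple of \(\pi/2\). Since \(\Sigma'\cap J\Sigma'=\emptyset\),
the set \(\widehat\Sigma'\) is an embedded copy of
\((\Sigma'\times T)/\{\pm1\}\). It is Legendrian by the equation of \(T\).
Its metric is the product of \(4/m\) times the metric of \(\Sigma'\) with a
fixed flat metric on \(T\). Its phase is that of \(\Sigma'\) plus
\(4\theta_0+\sum_{j\geq1}\theta_j\) and a constant, which we absorb into
\(\Omega\). So \(\widehat\Sigma\) is special Legendrian, and \(\cW\) is
multiplied by a fixed positive constant.

Use the symmetry class generated by \(T\), by \(G\), and by \(I\) combined
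with conjugation of the new coordinates. Its potentials are the invariant
potentials on \(\Sigma\), and on them the Jacobi operator is
\(\frac m4\Delta_\Sigma-2m=\frac m4(\Delta_\Sigma-8)\). So \(E\) is
unchanged. The potential of \(\widehat\Sigma_{\Phi(u)}\) is
\(\frac4mu+O(|u|^2)\). Its phase is the function \(F(\Phi(u))\in E\),
composed with a diffeomorphism that is \(O(|u|)\)-close to the identity.
Thus \eqref{eq:reducing} holds after we rescale the identification
\(E=\C^N\).
\end{proof}

\section{Non-Integrability of the Cones}

\subsection{The obstruction equations}\label{sec:equations}

Let \(\mathcal Q\) be as in Theorem~\ref{thm:slow}. For each
\(q\in\mathcal Q\) with \(q\leq1/4\), write
\[
 \rho=1+\frac1{2q}=a+\frac js,\qquad a\geq3,\quad 0\leq j<s,
\]
with integers \(a,j,s\), taking \(s=1\) when \(\rho\) is an integer. In
particular, \(\rho>3\) when \(s>1\). Introduce a block of variables
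\(x_0,\dots,x_{s-1}\), put \(x_s=x_0^2\), and take the polynomials
\begin{equation}\label{eq:block}
 p_i=x_0x_{i+1}-x_1x_i\quad(1\leq i<s),\qquad
 h=x_0^{a-1}x_j,\qquad x_i^{a+1}\quad(0\leq i<s).
\end{equation}
The \(p_i\) vanish on the arc \(x_i=\sigma^{s+i}\), along which
\(|h|=|x_0|^\rho\). Add one more block, with a single variable \(x_*\) and
the polynomial \(x_*^2\). Let \(g\) consist of all these polynomials,
together with all products of two variables from different blocks.

The scheme \(Z=\{g=0\}\) is supported at the origin, every entry of \(g\)
lies in \(\fm^2\), and \(x_*\fm=0\) in \(\cO_Z\). By
Propositions~\ref{prop:curves}, \ref{prop:volume} and \ref{prop:product},
for every \(m\geq4\) there is a regular cone \(\bC\subset\C^m\) whose
reduced volume is
\begin{equation}\label{eq:model}
 W(x,t)=\sH_{(x,t)}\bigl(g(x),g(x)\bigr),\qquad (x,t)\in\C^n\times\C^k=E .
\end{equation}
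In particular \(W=O(|(x,t)|^4)\), and the quartic part of \(W\) is positive
on the punctured \(x_*\)-axis.

\subsection{A torus in dimension three}\label{sec:torus}

Put \(\lambda^0=(3,5,-8)\). For \(\lambda\) near \(\lambda^0\) with
\(\sum\lambda_j=0\) and \(\sum\lambda_j^2=98\), let \(O_\lambda\) be the oval
\(\{x\in S^2:\sum\lambda_jx_j^2=0,\ x_3>0\}\). Following Joyce
\cite{JoyceQuadrics}, solve
\[
 \dot w_j=i\lambda_j\overline{w_kw_l}\quad(\{j,k,l\}=\{1,2,3\}),\qquad
 w_j(0)=\sqrt{1+\lambda_j\xi},
\]
where \(\xi\) is a small real parameter. Then \(A=\re(w_1w_2w_3)\) is
constant and \(|w_j|^2=1+\lambda_jv\). With
\(e=\lambda_1\lambda_2\lambda_3\), we have \(v(0)=\xi\), \(\dot v(0)=0\) and
\begin{equation}\label{eq:oscillator}
 \ddot v=-196v+6ev^2,\qquad
 \frac{d}{ds}\arg w_j=\frac{\lambda_jA}{1+\lambda_jv}.
\end{equation}
The map \((s,x)\mapsto(x_jw_j(s))_j\) is a special Legendrian immersion of
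\(\R\times O_\lambda\), with phase independent of \(\lambda\) and \(\xi\).
Indeed, the contact form pulls back to \(A\sum\lambda_jx_j^2\,ds=0\). The
complex determinant of a tangent frame of the cone is a real multiple of
\(i\sum_j\lambda_j^2x_j^2|w_kw_l|^2\).

For \(\lambda=\lambda^0\) and \(\xi=0\), the image is the torus \(\Sigma\) in
\eqref{eq:torus}. If two points have the same image, their values of \(s\)
differ by a multiple of \(\pi\). So \(\Sigma\) is the embedded quotient of
\(\R\times O_{\lambda^0}\) by \((s,x)\mapsto(s+\pi,-x_1,-x_2,x_3)\).

We expand \eqref{eq:oscillator} up to errors \(O(\xi^3)\). The period of an
oscillation of \(\ddot v+\omega^2v=bv^2\) with amplitude \(\xi\) is
\(\frac{2\pi}\omega(1+\frac{5b^2}{12\omega^4}\xi^2)\). So the period \(s_0\)
of \(v\), the means over one period, and \(A\) are
\[
 s_0=\frac\pi7\Bigl(1+\frac{15e^2}{16\cdot7^4}\xi^2\Bigr),\qquad
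 \langle v^2\rangle=\frac{\xi^2}2,\qquad
 \langle v\rangle=\frac{3e}{196}\xi^2,\qquad
 A=1-\frac{49}2\xi^2 .
\]
Over one period, \(\arg w_j\) increases by
\(\Theta_j=s_0A\lambda_j(1-\lambda_j\langle v\rangle+\lambda_j^2\langle
v^2\rangle)+O(\xi^3)\). We have \(\sum\Theta_j=0\), because \(w_1w_2w_3\) is
periodic and close to \(1\). Using \(\sum\lambda_j^3=3e\) and
\(\sum\lambda_j^4=2\cdot7^4\), we find
\[
 \Theta=\frac\pi7\lambda+O(\xi^2),\qquad
 \lambda\cdot\Theta=98\,\frac\pi7\Bigl(1-\frac{3e^2}{16\cdot7^4}\xi^2\Bigr)
 +O(\xi^3).
\]
The implicit function theorem now gives \(\lambda(\xi)=\lambda^0+O(\xi^2)\)
for which
\begin{equation}\label{eq:period}
 \Theta=\frac\pi7\,\ell(\xi)\lambda^0,\qquad
 \ell(\xi)=1-c_0\xi^2+O(\xi^3),\qquad c_0=\frac{3\cdot120^2}{16\cdot7^4}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:nonint}]
For \(m\geq4\), take the cone of Section~\ref{sec:equations} and restrict
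\(\Phi\) to the real \(x_*\)-axis. By \eqref{eq:gradient} and
\eqref{eq:model}, this curve satisfies the hypotheses of
Lemma~\ref{lem:quartic}.

For \(m=3\), consider the immersion with parameters \(\lambda(\xi)\) and
\(\xi\). It is invariant under \(\operatorname{diag}(-1,-1,1)\) and under
\(\operatorname{diag}(e^{i\Theta_j})\). By \eqref{eq:period}, the second map
acts on \(\R\times O_{\lambda^0}\) as translation by \(\pi\ell/7\). So the
immersion has a potential \(f_\xi(s,x)\) on this cylinder that is even in
\((x_1,x_2)\), has period \(\pi\ell/7\) in \(s\), and satisfies
\(F(f_\xi)=0\).

Put \(\mu=\sum(\lambda_j^0x_j)^2\). By \eqref{eq:oscillator}, the first
variation of \(\arg w_j\) in \(\xi\) is \(-(\lambda_j^0)^2\sin(14s)/14\).
Taking the component along \(JR\) gives
\[
 f_\xi=\xi u+O(\xi^2),\qquad u=\tfrac1{28}\,\mu\sin14s,
\]
on bounded sets. The function \(\tilde f_\xi(s,x)=f_\xi(\ell s,x)\) has
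period \(\pi/7\), so it descends to \(\Sigma\).

The operator \(F\) is invariant under translations in \(s\). The metric of
the link is \(\mu\,ds^2\) plus the metric of the oval, so the only term of
\(\cJ\) with derivatives in \(s\) is \(-\mu^{-1}\partial_s^2\). Hence
\[
 F(\tilde f_\xi)=-(\ell^2-1)\,\xi\mu^{-1}u_{ss}+O(\xi^4)
 =-392\,c_0\,\xi^3\mu^{-1}u+O(\xi^4).
\]
The leading coefficient has nonzero pairing with \(u\). By
\eqref{eq:first-variation}, \(\cW(\tilde f_\xi)-\cW(0)\) vanishes to order
exactly four, and Lemma~\ref{lem:quartic} applies.
\end{proof}

\section{The Reduced Flow and Its Slow Trajectories}\label{sec:flow}

\subsection{Reduction to an ordinary differential equation}

\begin{proposition}\label{prop:flow}
Let \(W\) be the reduced volume of a reducing family, and put
\(\kappa=1/(2m(m+2))\). There is a constant \(C\) such that, for every small
\(\varepsilon>0\), there is a Lipschitz vector field \(X\) on
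\(\{v\in E:|v|<\varepsilon\}\) with
\begin{equation}\label{eq:X}
 |X+\kappa\nabla W|\leq C\varepsilon|\nabla W|
\end{equation}
and the following property. For each trajectory \(v(\tau)\), \(\tau\geq0\),
of \(X\), there is a smooth solution of \(\cE(f)=0\) on
\((0,\infty)\times\Sigma\) with
\begin{equation}\label{eq:profile}
 \|f-v(s)\|_{C^{2,\alpha}([s,s+1]\times\Sigma)}\leq C|v(s)|^2
 \qquad(s\geq0).
\end{equation}
\end{proposition}

\begin{proof}
We seek \(f=\Phi(v(\tau))+w\), where \(w\) is invariant and \(Pw=0\). Put
\(p=\dot v\) and \(\zeta=(p,w)\). Then
\[
 \cE(f)=\mathcal A\zeta+\mathcal N(v,\zeta),\qquad
 \mathcal A\zeta=(m+2)p-\dot p+\cL w .
\]
Here \(\mathcal N\) is a smooth pointwise function of \(y\), \(v\), \(p\),
\(\dot p\) and the second jet of \(w\). It vanishes to second order at
\((v,\zeta)=0\), takes invariant values, and satisfies
\(\mathcal N(v,0)=F(\Phi(v))\).

Let \(|\zeta|_s\) be the sum of the \(C^{1,\alpha}\) norm of \(p\) and the
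\(C^{2,\alpha}\) norm of \(w\) on the slab \(s\leq\tau\leq s+1\). Put
\(\|\zeta\|_\delta=\sup_{s\in\R}e^{-\delta|s|}|\zeta|_s\), and measure
forcing terms by the corresponding \(C^{0,\alpha}\) norm.

On \(E\), the operator \(m+2-\partial_\tau\) has an exponentially decaying
Green function. On a complementary eigenspace of \(\Delta_\Sigma\) with
eigenvalue \(\lambda\neq2m\), the characteristic roots of \(\cL\) are
\[
 \tfrac12\Bigl(m+2\pm\sqrt{(m-2)^2+4\lambda}\Bigr).
\]
They are real, and are uniformly separated from each other and from zero.
So the Green kernel of \(\cL\) on the complement decays exponentially as an
operator on \(L^2(\Sigma)\). Convolution and interior elliptic estimates
then invert \(\mathcal A\), as in \cite[Lemma~5.2]{ChenLien}. The inverse
commutes with translations. It is bounded for the weight \(0\) and for a
fixed small weight \(\delta>0\).

Choose \(\chi:E\to\{|v|\leq2\varepsilon\}\) equal to the identity on
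\(\{|v|\leq\varepsilon\}\), with \(|D\chi|\leq C\) and
\(|D^2\chi|\leq C/\varepsilon\). For \(v_0\in E\), consider the equation
\begin{equation}\label{eq:fixed}
 \zeta=-\mathcal A^{-1}\mathcal N(\chi(v),\zeta),\qquad
 v(\tau)=v_0+\int_0^\tau p,
\end{equation}
on the set \(\{\|\zeta\|_0\leq\varepsilon\}\), which is complete for
\(\|\cdot\|_\delta\). On this set
\(\|\mathcal N(\chi(v),\zeta)\|_0\leq C\varepsilon^2\). Integration from
\(0\) is bounded for the weight \(\delta\), so
\begin{equation}\label{eq:lipschitz}
 \|\mathcal N(\chi(v),\zeta)-\mathcal N(\chi(v'),\zeta')\|_\delta
 \leq C\varepsilon\bigl(|v_0-v_0'|+\|\zeta-\zeta'\|_\delta\bigr).
\end{equation}
For small \(\varepsilon\), the contraction principle gives a unique solution
of \eqref{eq:fixed}, depending on \(v_0\) in a Lipschitz way. Define
\(X(v_0)=p(0)\). By uniqueness, the translate of this solution by \(s\) is
the solution for \(v(s)\). Thus \(\dot v=X(v)\).

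For \(|v_0|<\varepsilon\), apply \eqref{eq:lipschitz} with \(v_0'=v_0\) and
\(\zeta'=0\). This gives
\[
 \|\zeta+\mathcal A^{-1}F(\Phi(v_0))\|_\delta\leq C\varepsilon\|\zeta\|_\delta,
 \qquad\text{and hence}\qquad
 \|\zeta\|_\delta\leq C\|F(\Phi(v_0))\|_{C^{0,\alpha}} .
\]
The \(p\)-component of \(\mathcal A^{-1}F(\Phi(v_0))\) is the constant
\(PF(\Phi(v_0))/(m+2)\). So \eqref{eq:X} follows from \eqref{eq:gradient}.
Along a trajectory in \(\{|v|<\varepsilon\}\), the cutoff is the identity
and \(\cE(f)=0\). Translating the last estimate gives
\(|\zeta|_s\leq C|v(s)|^2\), which implies \eqref{eq:profile}. Smoothness
follows from elliptic regularity.
\end{proof}

\subsection{Slow trajectories}

\begin{lemma}\label{lem:leading}
Suppose that \(W=W_d+O(|v|^{d+1})\), where \(W_d\) is homogeneous of degree
\(d\geq3\) and is positive somewhere. For small \(\varepsilon\), the field
\(X\) has a trajectory with \(|v(\tau)|\asymp\tau^{-1/(d-2)}\) as
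\(\tau\to\infty\).
\end{lemma}

\begin{proof}
We have \(X=-\kappa\nabla W_d+O(\varepsilon|v|^{d-1})\). Choose a regular
value \(c>0\) of \(W_d\) on the unit sphere that is below the maximum, and
put
\[
 \cV=\{v:\ 0<|v|\leq\varepsilon/2,\ W_d(v)\geq c|v|^d\}.
\]
For small \(\varepsilon\), we have \(\frac d{d\tau}|v|\asymp-|v|^{d-1}\) in
\(\cV\), and \(W_d(v/|v|)\) strictly decreases along \(X\) where it equals
\(c\). So backward trajectories can leave \(\cV\) only through the sphere
\(|v|=\varepsilon/2\). Flow backward from points of \(\cV\) that tend to
zero. The exit times tend to infinity. Hence the forward trajectory of a
limit of the exit points stays in \(\cV\), and it has the stated decay.
\end{proof}

\begin{lemma}\label{lem:valley}
Let \(W\) be as in \eqref{eq:model}, and let \(q\in\mathcal Q\) with
\(q\leq1/4\). For small \(\varepsilon\), the field \(X\) has a trajectory
with \(|v(\tau)|\asymp\tau^{-q}\) as \(\tau\to\infty\).
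\end{lemma}

\begin{proof}
Let \(x_0,\dots,x_{s-1}\) be the block \eqref{eq:block} belonging to \(q\),
and let \(x'\) denote the variables of the other blocks. For a large
constant \(M\), put
\[
 \cV=\{(x,t):\ x_0\neq0,\ W(x,t)\leq M|x_0|^{2\rho}\}.
\]
Terms \(o(\cdot)\) below refer to the limit \((x,t)\to0\) in \(\cV\), with
\(M\) fixed.

\emph{Coordinates on \(\cV\).} Write \(x_0=\sigma^s\) and
\(x_i=\sigma^{s+i}\xi_i\), so that \(\xi_0=\xi_s=1\). Put
\(\pi_i=\xi_{i+1}-\xi_1\xi_i\) for \(1\leq i<s\), and \(\pi'=x'/x_0\). Then
\[
 p_i=\sigma^{2s+i+1}\pi_i,\qquad x_0x'=\sigma^{2s}\pi' .
\]
These are entries of \(g\), so they are \(O(|x_0|^\rho)\) in \(\cV\). We have
\(\rho>2\), and \(2s+i+1\leq3s<s\rho\) when \(s>1\). It follows that
\((\pi,\pi')=o(1)\).

For \(s>1\), the recursion \(\xi_{i+1}=\xi_1\xi_i+\pi_i\) gives
\(\xi_1^s=1+o(1)(1+|\xi_1|)^{s-2}\). So \(\xi_1\) is close to a root of
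unity, and we can choose the root \(\sigma\) so that every \(\xi_i\) is
\(1+o(1)\). The matrix \(\partial\pi/\partial\xi\) is invertible at
\(\xi=(1,\dots,1)\). Indeed, an element of its kernel satisfies
\(\delta\xi_i=i\,\delta\xi_1\) and \(\delta\xi_s=0\). Hence
\((\sigma,\pi,\pi',t)\) are local coordinates, in which \(\xi\) is a
holomorphic function of \(\pi\) and \(h=\sigma^{s\rho}\xi_j(\pi)\). In
particular,
\begin{equation}\label{eq:size}
 |x|\asymp|x_0|,\qquad |h|=(1+o(1))|x_0|^\rho,\qquad
 W\asymp|x_0|^{2\rho}\qquad\text{in }\cV .
\end{equation}

Split \(g=(g^1,h,g^2)\), where \(g^1=(p,x_0x')\). The entries of \(g^2\) are
the powers \(x_i^{a+1}\), the products \(x_ix'\) with \(i\geq1\), and
polynomials of order at least two in \(x'=O(|x_0|^{\rho-1})\). They are
\(o(|x_0|^\rho)\), and so are their derivatives along the scalings of the
individual coordinates \(\sigma,\pi_i,\pi'\).

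\emph{Gradient estimates.} Let \(A_1\) be the real vector field that scales
\((\pi,\pi')\), with \(\sigma\) and \(t\) fixed. Let \(A_2\) be the one that
scales \(\sigma^{s\rho}\), with \(g^1\) and \(t\) fixed. Then
\(|A_1|=o(|x_0|)\), \(|A_2|\leq C|x_0|\), and
\[
 A_1g=(g^1,0,0)+o(|x_0|^\rho),\qquad A_2g=(0,h,0)+o(|x_0|^\rho).
\]
Differentiating the coefficients of \(\sH\) along these fields contributes
\(O(|x_0|W)\). Therefore
\[
 (A_1+A_2)W=(2+o(1))W,\qquad |A_2W|\leq C_0W^{1/2}|x_0|^\rho+o(W),
\]
where \(C_0\) is independent of \(M\). The first identity and
\eqref{eq:size} give
\begin{equation}\label{eq:lojasiewicz}
 |\nabla W|\geq cW/|x_0|\geq c'W^{1-1/(2\rho)}\qquad\text{in }\cV .
\end{equation}
Fix \(M>4C_0^2\), large enough that \(\cV\) contains the small points with
\(\pi=0\) and \(\pi'=0\). Where \(W=M|x_0|^{2\rho}\), we have \(A_1W\geq W\).
Since \(|A_1|=o(|x_0|)\), it follows that \(W/|x_0|=o(|\nabla W|)\) there.

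\emph{The trajectories.} By \eqref{eq:X}, we have
\(\dot W\leq-c|\nabla W|^2\) and \(|\dot v|\leq C|\nabla W|\) along \(X\). At
a point where \(W=M|x_0|^{2\rho}\), this gives
\[
 \frac d{d\tau}\log\frac W{|x_0|^{2\rho}}
 \leq-\frac{c|\nabla W|^2}W+\frac{C|\nabla W|}{|x_0|}<0
\]
once \(\varepsilon\) is small. The remaining boundary points of \(\cV\) are
zeros of \(W\geq0\). They are zeros of the Lipschitz field \(X\), so they
are not reached in finite time. Hence trajectories stay in \(\cV\) as long
as \(|v|<\varepsilon\).

By \eqref{eq:lojasiewicz}, we have \(\dot W\leq-cW^{2-1/\rho}\) and
\(|\dot v|\leq-C\frac d{d\tau}W^{1/(2\rho)}\). Since \(q=1/(2\rho-2)\), this
yields
\begin{equation}\label{eq:length}
 \int_\tau^\infty|\dot v|\leq CW(v(\tau))^{1/(2\rho)}\leq C'\tau^{-q}.
\end{equation}
Fix a small closed ball \(\{|t|\leq\delta\}\). Choose \(x^\circ\neq0\) with
\(\pi=0\) and \(\pi'=0\), much smaller than \(\delta\). By
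\eqref{eq:length}, the trajectory from \((x^\circ,t)\) exists for all time
and converges to a point \((0,t_\infty(t))\) with
\(|t_\infty(t)-t|\leq\delta\). The convergence is uniform in \(t\), so
\(t_\infty\) is continuous. Brouwer's theorem, applied to
\(t\mapsto t-t_\infty(t)\), gives a trajectory that converges to the origin.
By \eqref{eq:length}, it satisfies \(|v(\tau)|\leq C\tau^{-q}\).

For large \(\tau\), choose \(\tau'<\tau\) with
\(|x_0(\tau')|=2|x_0(\tau)|\). Since
\(\int_{\tau'}^\tau|\dot v|^2\leq CW(v(\tau'))\), the Cauchy--Schwarz
inequality gives
\[
 |x_0(\tau)|\leq C\int_{\tau'}^\tau|\dot v|
 \leq C\bigl(\tau W(v(\tau'))\bigr)^{1/2}\leq C\tau^{1/2}|x_0(\tau)|^\rho .
\]
Hence \(|x_0(\tau)|\geq c\tau^{-q}\).
\end{proof}

\section{Proof of the Geometric Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Take the cone \(\bC\) of Section~\ref{sec:equations}. For each
\(q\in\mathcal Q\) there is a trajectory with \(|v(\tau)|\asymp\tau^{-q}\).
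It is given by Lemma~\ref{lem:leading} with \(d=4\) if \(q=1/2\), and by
Lemma~\ref{lem:valley} otherwise. Let \(L_q\) be the graph of the
corresponding potential from Proposition~\ref{prop:flow}, together with the
origin.

Away from the origin, \(L_q\) is a smooth embedded special Lagrangian. Every
loop in it can be pushed to radius \(r\), where its Liouville period is
\(O(r^2)\). So \(L_q\) is exact. Its slice at radius \(r\) has volume
\(O(r^{m-1})\), so it has finite mass and no boundary at the origin.

By \eqref{eq:profile}, the rescaling \(r^{-1}L_q\) is the graph of
\[
 \nu_r=-J\nabla\bigl(|z|^2v(\tau)\bigr)+O_{C^1}\bigl(|v(\tau)|^2\bigr),
 \qquad \tau=-\log r .
\]
The first term is an injective linear function of \(v(\tau)\) on the
finite-dimensional space \(E\). So \(\|\nu_r\|_{C^1}\asymp|v(\tau)|\), which
is \eqref{eq:rate}. In particular, the unique tangent cone is \(\bC\) with
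multiplicity one. Planes are Jacobi integrable and \(\bC\) is not, so the
origin is singular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let \(\mathcal H\subset\R^3\) be the plane \(\sum y_j=0\), and let
\(\Lambda_0=\Z^3\cap\mathcal H\). The link of \(C_{HL}^3\) is
\(\mathcal H/2\pi\Lambda_0\), embedded by \(y\mapsto3^{-1/2}(e^{iy_j})_j\).
For \(k\in\mathcal H\), the function \(e^{ik\cdot y}\) has Laplace eigenvalue
\(3|k|^2\). Put
\[
 k_1=\tfrac17(3,5,-8),\qquad k_2=\tfrac17(5,-8,3),\qquad
 k_3=\tfrac17(-8,3,5),\qquad \theta_a=k_a\cdot y .
\]
These vectors have squared length two and sum to zero. For
\(n\in\Lambda_0\),
\begin{equation}\label{eq:residues}
 7(k_1\cdot n,\,k_2\cdot n,\,k_3\cdot n)\equiv j\,(1,4,2)\pmod7,
 \qquad j=7k_1\cdot n,
\end{equation}
and \(j=-2\) for \(n=(1,-1,0)\). So
\(\Lambda=\{n\in\Lambda_0:k_1\cdot n\in\Z\}\) has index seven, and each
\(e^{i\theta_a}\) is defined on the cover \(\Sigma=\mathcal H/2\pi\Lambda\).

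Use the symmetry class generated by the translations that fix every
\(e^{i\theta_a}\), the cyclic permutations of the coordinates, and complex
conjugation. Invariant potentials are odd and have frequencies in the
hexagonal lattice \(\Z k_1+\Z k_2\). The only vectors of squared length two
in this lattice are the \(\pm k_a\). Hence \(E=\R u\), where
\(u=\sum_a\sin\theta_a\).

\emph{The cubic term.} Let \(W\) be the reduced volume of a reducing family.
We claim that its cubic part is nonzero. Write \(f_j\) for the derivative of
\(f\) along the projection of the \(j\)-th coordinate vector to
\(\mathcal H\). By \cite[Section~2]{ChenLien}, a nearby Legendrian can be
written as \(z_j=e^{-if}(\frac13+f_j)^{1/2}e^{iy_j}\), and its phase is then
\[
 \tfrac12\cJ f+\tfrac92\sum_jf_jf_{jj}+O\bigl(\|f\|_{C^2}^3\bigr).
\]
This formula is local, so it holds on the cover. If the cubic part of \(W\)
vanished, then by \eqref{eq:gradient} the links \(\Sigma_{\Phi(\xi u)}\) would
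have phase \(O(\xi^3)\). In these coordinates, their initial velocity is a
nonzero multiple of \(u\). Pairing the terms of order \(\xi^2\) with \(u\)
would give
\[
 0=\int_\Sigma u\sum_ju_ju_{jj}=-\frac12\int_\Sigma\sum_ju_j^3 .
\]
But \(u_j=\sum_a(k_a)_j\cos\theta_a\), and the mean of \(u_j^3\) is
\(\frac32\prod_a(k_a)_j=-180/343\) for each \(j\). This proves the claim.

A nonzero cubic is positive somewhere. So Lemma~\ref{lem:leading} and
Proposition~\ref{prop:flow} give a solution with
\begin{equation}\label{eq:three}
 f=\xi(s)u+O(s^{-2})\ \text{ in }C^{2,\alpha}([s,s+1]\times\Sigma),
 \qquad |\xi(s)|\asymp s^{-1}.
\end{equation}
As in the previous proof, its graph is an exact immersed special Lagrangian
germ satisfying \eqref{eq:rate} with \(q=1\). Its tangent cone is
\(C_{HL}^3\) with multiplicity seven.

\emph{Embeddedness.} Two sheets meet only where
\(d\bigl(r^2(f-f\circ\gamma)\bigr)=0\) for a nontrivial deck translation
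\(\gamma\). By \eqref{eq:three} and compactness, it is enough to show that
\(u\circ\gamma-u\) has no zero that is also a critical point.

Represent \(\gamma\) by a vector in \(2\pi\Lambda_0\), and put
\[
 \gamma_a=k_a\cdot\gamma,\qquad c_a=\sin(\gamma_a/2),\qquad
 Z_a=c_ae^{i(\theta_a+\gamma_a/2)} .
\]
Then \(u\circ\gamma-u=2\sum_a\re Z_a\). By \eqref{eq:residues}, the numbers
\(|c_a|\) are \(\sin\frac\pi7\), \(\sin\frac{2\pi}7\) and
\(\sin\frac{3\pi}7\) in some order. Since \(\sum\theta_a=\sum\gamma_a=0\), the
product \(Z_1Z_2Z_3=c_1c_2c_3\) is real.

At a critical point we have \(\sum_ak_a\im Z_a=0\). So \(Z_a=x_a+ib\) with
real \(x_a\) and a common real \(b\). If the point is also a zero, then
\(\sum x_a=0\), and
\[
 0=\im(Z_1Z_2Z_3)=-b\Bigl(b^2+\tfrac12\sum_ax_a^2\Bigr).
\]
Hence \(b=0\), and \(\sum_a\pm|c_a|=0\) for some choice of signs. This is
impossible, because the largest of the three numbers satisfies
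\(\sin\frac{3\pi}7<\sin\frac\pi7+\sin\frac{2\pi}7\). The germ is therefore
embedded near the origin.
\end{proof}

\end{document}
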